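\documentclass[a4paper,11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Aff}{\mathrm{Aff}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Hess}{\mathrm{Hess}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\mathsf{T}}

\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{step}[lemma]{Step}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{remark}[lemma]{Remark}

\title{\sffamily\bfseries Forms in $n$ variables with the same representation numbers}
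\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $F$ and $G$ be positive definite forms of degree $d>2$ in any number of variables, with $F$ non-singular. We prove that they represent every number equally often if and only if they differ by a rational change of variables satisfying an explicit lattice covering condition. We obtain the same classification for inhomogeneous polynomials, and rational equivalence in every degree $d\geq 3$ for representations by positive integers.
\end{abstract}

\section{Introduction}
How much of a form is determined by its values at integer points? For binary forms of degree at least $3$ with non-zero discriminant, the answer was found by Fouvry and Koymans \cite{FK1,FK2,FK3}. Two such forms with the same value set are $\GL(2,\Q)$--equivalent, and the descent from $\Q$ to $\Z$ is governed by coverings of $\Z^2$ by lattices built from the automorphism group. Following a suggestion of Waldschmidt, they also counted values with multiplicities, and showed that these determine the $\GL(2,\Z)$--class \cite[\S 1.2]{FK1}. In this paper we treat the problem with multiplicities in $n$ variables, with no condition linking the degree to $n$.

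Our polynomials have real coefficients. A form $F$ is \emph{non-singular} if its gradient $\nabla F$ has no zero in $\C^n\setminus\{0\}$. A non-constant polynomial $P$ is \emph{definite} if its leading form is positive on $\R^n\setminus\{0\}$. We then put
$$
R(P;m):=\vert\{x\in\Z^n : P(x)=m\}\vert \qquad (m\in\R),
$$
and we write $P\sim_{\rm mu}Q$ if $R(P;m)=R(Q;m)$ for all $m$. Let $\Aff(n,\Q)$ be the group of maps $x\mapsto Bx+b$ with $B\in\GL(n,\Q)$ and $b\in\Q^n$, and define $\Aff(n,\Z)$ likewise. We call $P$ and $Q$ \emph{equivalent} if $Q=P\circ\gamma$ for some $\gamma\in\Aff(n,\Q)$, and we set
$$
\Aut(P,\Q):=\{\sigma\in\Aff(n,\Q) : P\circ\sigma=P\}.
$$
For a non-singular form of degree at least $3$, this is a finite subgroup of $\GL(n,\Q)$.

The numbers $P(x)$, for $x\in\Z^n$, are the eigenvalues of the elliptic operator $P(\nabla/2\pi i)$ on $\R^n/\Z^n$. For quadratic forms, $\sim_{\rm mu}$ is therefore the relation of isospectrality between flat tori. It implies $\GL(n,\Z)$--equivalence for $n\leq 3$ by a theorem of Schiemann \cite{Sc}, but not for $n\geq 4$; see \cite{Mi,CS} and the survey \cite{NRR}. In higher degree, all isospectral pairs can be described.

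\begin{corollary}\label{cForms}
Let $F$ and $G$ be definite forms of degree $d\geq 4$ in $n$ variables, with $F$ non-singular. The following statements are equivalent:
\begin{enumerate}
\item $F\sim_{\rm mu}G$,
\item $\sum_{m\leq X}\bigl(R(F;m)-R(G;m)\bigr)=o\bigl(X^{(n-1)/(2d)}\bigr)$ as $X\to\infty$,
\item $G=F\circ\gamma$ for some $\gamma\in\GL(n,\Q)$ such that $L:=\gamma(\Z^n)$ satisfies
\begin{equation}\label{covering}
\sum_{\sigma\in\Aut(F,\Q)}\one_{\sigma(L)}=\sum_{\sigma\in\Aut(F,\Q)}\one_{\sigma(\Z^n)}.
\end{equation}
\end{enumerate}
\end{corollary}

The identity \eqref{covering} is a version with multiplicities of the coverings in \cite{FK3}. Its sufficiency is immediate, and is in the spirit of Sunada's construction \cite{Su}. The point is that no other mechanism exists. Solutions that are not $\GL(n,\Z)$--equivalent already occur for $n=3$, one dimension earlier than for quadratic forms.

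\begin{example}\label{exTernary}
Let
$$
f(X,Y):=2X^6-15X^5Y+48X^4Y^2-41X^3Y^3+3X^2Y^4+3XY^5+2Y^6.
$$
The definite non-singular sextics
$$
F:=f(X+4Y,\,2Z)+X^6,\qquad G:=f(X+4Y+2Z,\,2Z)+X^6
$$
satisfy $F\sim_{\rm mu}G$, and they are not $\GL(3,\Z)$--equivalent (see \S\ref{sExample}). So the theorem of Fouvry and Koymans on multiplicities does not extend verbatim to three variables.
\end{example}

The classification remains valid in the presence of terms of lower degree.

\begin{corollary}\label{cPoly}
Let $P$ be a definite polynomial of degree $d\geq4$ in $n$ variables, with non-singular leading form. Let $Q$ be a definite polynomial of degree at most $d$ in any number of variables. Then $R(P;m)=R(Q;m)$ for all large $m$ if and only if $Q=P\circ\gamma$ for some $\gamma\in\Aff(n,\Q)$ such that $L=\gamma(\Z^n)$ satisfies \eqref{covering}, with $P$ in place of $F$. In that case $P\sim_{\rm mu}Q$.

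The number of $\Aff(n,\Z)$--classes of such $Q$ is bounded in terms of $n$ alone. It equals $1$ if $\Aut(P,\Q)\subseteq\Aff(n,\Z)$.
\end{corollary}

Definite forms have even degree. Odd degrees are reached by taking the variables in $\N=\{1,2,\ldots\}$, as in Waring's problem.

\begin{corollary}\label{cPositive}
Let $F$ and $G$ be forms of degree $d\geq3$ in $n$ variables, positive on $[0,\infty)^n\setminus\{0\}$, with $F$ non-singular. Suppose that the equations $F(x)=m$ and $G(x)=m$ have the same number of solutions in $\N^n$ for all large $m$. Then $F$ and $G$ are $\GL(n,\Q)$--equivalent. If $\Aut(F,\Q)\subseteq\{\pm{\rm id}\}$, they differ by a permutation of the variables.
\end{corollary}

Theta series of quadratic forms satisfy many algebraic identities, because they are modular. The opposite happens in higher degree. Call a form \emph{indecomposable} if it is not equivalent to a sum of two forms in disjoint sets of variables.

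\begin{corollary}\label{cTheta}
Fix $d\geq4$. Let $F$ run over representatives of the equivalence classes of indecomposable, definite, non-singular forms of degree $d$ with rational coefficients, in all numbers of variables. Then the functions $\Theta_F(q):=\sum_{x\in\Z^n}q^{F(x)}$, for $0<q<1$, are algebraically independent over $\C$.
\end{corollary}

These four statements come from a single theorem on linear relations between representation numbers. It requires two definitions.

\begin{definition}
A form $F$ of degree $d\geq2$ in $X_1,\ldots,X_n$ is \emph{admissible} if the only polynomials $a_1,\ldots,a_n$ satisfying $\sum_i X_i\,a_i(\nabla F)=0$ are $a_1=\cdots=a_n=0$.
\end{definition}

Non-singular forms of degree at least $3$ are admissible, by Lemma \ref{lAdmissible}.

\begin{definition}
A function $w:\Q^n\to\C$ is a \emph{weight} if, for some integer $M\geq1$ and some finite set of non-constant affine functions $\ell$ with rational coefficients, $w$ is supported on $M^{-1}\Z^n$ and $w(x)$ depends only on $x\bmod M\Z^n$ and on the signs of the $\ell(x)$. A weight is \emph{flat} if it is supported on finitely many affine hyperplanes.

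Let $P$ be a polynomial of degree $d\geq1$ with leading form $F$. The pair $(P,w)$ is \emph{positive} if $F(x)\geq c\vert x\vert^d$ for some $c>0$ and all large $x$ in the support of $w$. We then put $R(P,w;m):=\sum_{P(x)=m}w(x)$.
\end{definition}

\begin{theorem}\label{main}
For $1\leq i\leq I$, let $(P_i,w_i)$ be a positive pair, with $P_i$ of degree $d_i$ in $n_i$ variables. Suppose that the leading form of $P_1$ is admissible. For each $i\geq2$, suppose that $P_i$ is not equivalent to $P_1$, and that either $d_i<d_1$, or $d_i=d_1$ and $n_i\leq n_1$. If
\begin{equation}\label{relation}
\sum_{i=1}^I R(P_i,w_i;m)=0\quad\text{for all large } m,
\end{equation}
then the weight $\sum_{\sigma\in\Aut(P_1,\Q)}w_1\circ\sigma$ is flat.

If all the $P_i$ are forms, the same conclusion holds with \eqref{relation} weakened to
\begin{equation}\label{weakrelation}
\sum_{m\leq X}\sum_{i=1}^I R(P_i,w_i;m)=o\bigl(X^{(n_1-1)/(2d_1)}\bigr).
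\end{equation}
\end{theorem}

A flat weight that is periodic is zero. So, by induction on $I$, the theorem finds all linear relations between the representation numbers, with periodic weights, of definite polynomials with admissible leading forms: they all come from rational changes of variables.

\begin{remark}
Some hypothesis on the leading form is needed. The classical identity
$$
\sum_{x,y\in\Z}(-1)^yq^{(4x+1)^2+8y^2}=q\prod_{j\geq1}(1-q^{8j})(1-q^{16j})=\sum_{x,y\in\Z}(-1)^{x+y}q^{(4x+1)^2+16y^2}
$$
is a relation between the inequivalent forms $X^2+8Y^2$ and $X^2+16Y^2$. It is also a relation between their squares, which are singular quartics. We also stress that multiplicities and positivity are both essential to our method. We prove nothing about the bare equality $F(\Z^n)=G(\Z^n)$, nor about indefinite forms on the whole of $\Z^n$.
\end{remark}

The rational equivalence in \cite{FK1} rests on a result of Fouvry and Waldschmidt \cite{FW}, which says that inequivalent binary forms have few common values. In more variables, the determinant method gives bounds of this nature when $d$ is very large in terms of $n$, as in the work of Salberger and Wooley \cite{SW}. For $d<n$ they cannot be expected, since an integral form then takes many of its values many times. Our proof does not count solutions of $F(x)=G(y)$. It is outlined in \S\ref{sOverview}.

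\section{\texorpdfstring{From Theorem \ref{main} to its corollaries}{From the theorem to its corollaries}}
We use Lemma \ref{lAdmissible} freely in this section.

\subsection{\texorpdfstring{Corollaries \ref{cForms} and \ref{cPoly}}{The classification}}
If $Q=P\circ\gamma$ and $L=\gamma(\Z^n)$, then $R(Q;m)=R(P,\one_{\sigma(L)};m)$ for every $\sigma\in\Aut(P,\Q)$. Hence \eqref{covering} implies $P\sim_{\rm mu}Q$.

Conversely, suppose that $R(P;m)=R(Q;m)$ for large $m$. If $\deg Q=d$, then $Q$ has $n$ variables, because $\sum_{m\leq X}R(P;m)\asymp X^{n/d}$. If $Q$ were not equivalent to $P$, Theorem \ref{main} would show that $\sum_\sigma\one_{\sigma(\Z^n)}$ is flat, which is false. So $Q=P\circ\gamma$. Now apply the theorem to the single pair $(P,\one_{\Z^n}-\one_L)$. The difference of the two sides of \eqref{covering} is flat and periodic, hence zero. When $P$ and $Q$ are forms, $\gamma$ is linear and we may use \eqref{weakrelation}. This proves Corollary \ref{cForms} and the first part of Corollary \ref{cPoly}.

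The $\Aff(n,\Z)$--class of $P\circ\gamma$ depends only on the orbit of $L$ under $\Gamma:=\Aut(P,\Q)$. If $\Gamma$ preserves $\Z^n$, then \eqref{covering} forces $L=\Z^n$. In general, $\vert\Gamma\vert$ is bounded in terms of $n$ by Minkowski's theorem on finite subgroups of $\GL(n,\Q)$. Comparing densities in \eqref{covering} shows that $L$ has covolume $1$. The sets $\sigma(L)$ cover $\Z^n$, so after moving $L$ in its orbit we may assume that $L\cap\Z^n$ has density at least $1/\vert\Gamma\vert$. Then $L=a+\Lambda$, where $a\in\Z^n$ and $\Lambda\cap\Z^n$ has the same index $j\leq\vert\Gamma\vert$ in $\Z^n$ and in the lattice $\Lambda$. Thus $L$ is a union of cosets of $j\Z^n$ in $j^{-1}\Z^n$, which leaves boundedly many possibilities.

\subsection{\texorpdfstring{Corollary \ref{cPositive}}{Positive variables}}
The same argument, with $\one_{\N^n}$ in place of $\one_{\Z^n}$, gives $G=F\circ B$ with $B\in\GL(n,\Q)$. It also shows that $\bigcup_\sigma\sigma(\N^n)$ and $\bigcup_\sigma\sigma B(\N^n)$ agree outside finitely many hyperplanes. Suppose that $\Aut(F,\Q)\subseteq\{\pm{\rm id}\}$, and let $\mathcal C=[0,\infty)^n$. Comparing limiting directions, and replacing $B$ by $\sigma B$ for a suitable $\sigma$, we get $B\mathcal C=\mathcal C$. Every coset of $\Z^n\cap B\Z^n$ in $\Q^n$ has points in the interior of $\mathcal C$ outside the hyperplanes, so $B\Z^n=\Z^n$. Hence $B$ is a permutation matrix.

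\subsection{\texorpdfstring{Corollary \ref{cTheta}}{Theta series}}
A non-constant monomial in the $\Theta_F$ is the theta series of a direct sum of the forms $F$, and this sum is definite and non-singular. By a theorem of Harrison \cite{Ha}, a non-singular form of degree at least $3$ determines its indecomposable summands up to order and equivalence. So distinct monomials correspond to inequivalent forms. A polynomial relation would give \eqref{relation}, with each $w_i$ a non-zero multiple of $\one_{\Z^{n_i}}$. Taking for $P_1$ a form with the most variables, we contradict Theorem \ref{main}.

\subsection{\texorpdfstring{Example \ref{exTernary}}{The ternary example}}\label{sExample}
Let $\omega=e^{2\pi i/3}$ and $z=X+Y\omega$. Then $f=3\vert z\vert^6+\omega z^6+\bar\omega\bar z^6$, so $f$ is definite with six distinct linear factors. The forms $F$ and $G$ are the restrictions of $\Phi(z,\tau):=f(z)+\tau^6$ to the lattices
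$$
L=\{(a+4b+2c\omega,\,a) : a,b,c\in\Z\}\quad\text{and}\quad \bar L=\{(\bar z,\tau) : (z,\tau)\in L\}.
$$
Both lie between $4(\Z[\omega]\times\Z)$ and $\Z[\omega]\times\Z$. The group $\Gamma$ of maps $(z,\tau)\mapsto(\zeta z,\pm\tau)$ with $\zeta^6=1$ preserves $\Phi$ and is normalized by conjugation.

Up to a sixth root of unity, each $z\in\Z[\omega]$ is congruent modulo $4$ to $0$, $1$, $2$ or $1+2\omega$. Hence $\bar z\equiv\zeta z\bmod 4$ for some $\zeta$ with $\zeta^6=1$. It follows that $\sum_{\sigma\in\Gamma}\one_{\sigma(L)}=\sum_{\sigma\in\Gamma}\one_{\sigma(\bar L)}$, and so $F\sim_{\rm mu}G$.

We check that $\Aut(\Phi,\Q)=\Gamma$. The Hessian determinant of $\Phi$ is $\tau^4H(z)$, where $H$ is a non-zero octic with $H(\omega z)=H(z)$. Real linear factors of $H$ come in triples, so they have multiplicity at most $2$. An automorphism therefore preserves $\tau$ and $H$ up to scalars, and so it preserves the plane $\tau=0$ and the line $z=0$. The finite group $\Aut(f,\Q)$ contains $z\mapsto\omega z$, so it preserves $\vert z\vert^2$. Its elements are thus $z\mapsto\alpha z$ with $\alpha^6=1$, or $z\mapsto\alpha\bar z$ with $\alpha^6=\omega$, where $\alpha\in\Q(\omega)$. The second case cannot occur.

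Finally, suppose that $(z,\tau)\mapsto(\zeta z,\pm\tau)$ maps $L$ onto $\bar L$. The image of $(1,1)$ gives $\zeta\equiv1\bmod2$, so $\zeta=\pm1$. But $(2\omega,0)$ lies in $L$ and not in $\bar L$. Hence $F$ and $G$ are not $\GL(3,\Z)$--equivalent.

\subsection{\texorpdfstring{Overview of Theorem \ref{main}}{Overview of the theorem}}\label{sOverview}
By Poisson summation, the representation numbers of $F$ oscillate at frequencies given by the critical values of $x\mapsto\xi\cdot x-F(x)$, for $\xi\in\Z^n$. This principle is classical in lattice point theory \cite{Hl,CdV}, and it is the flat case of the trace formula \cite{DG}. The difficulty is that different $\xi$, and different forms, may produce the same frequency. Independence of the frequencies is often taken as a hypothesis, as in \cite{Bl}.

Here the critical values are algebraic over the field of coefficients. By Hilbert's irreducibility theorem, for most $\xi$ they are all conjugate. So one coincidence between a critical value of $F$ and one of $G$ forces many more, which come from complex critical points. For an admissible form this gives $n$ independent equations, enough to recover a linear change of variables (Proposition \ref{key}). A quadratic form has a single critical value, and the argument then gives nothing for $n\geq2$.

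The terms of lower degree are read off from the complete stationary phase expansions at the multiples $k\xi$. These are computed in \S\ref{sSums}, and the proof is assembled in \S\ref{sBeginning} and \S\ref{sEnd}.

\section{Admissible forms, integer points and critical values}
\subsection{Admissible forms}
Admissibility is a linear condition on the coefficients of the $a_i$. So these coefficients may be taken in any field of definition of $F$, or in $\C$.

\begin{lemma}\label{lAdmissible}
Every non-singular form of degree at least $3$ is admissible. If $P$ has an admissible leading form $F$, then
\begin{enumerate}
\item the partial derivatives of $F$ are algebraically independent, so $\det\Hess F\neq0$,
\item the group $\{B\in\GL(n,\C) : F\circ B=F\}$ is finite, and $\Aut(P,\Q)$ embeds in it by taking linear parts,
\item if $\gamma\in\Aff(n,\Q)$ and $F\circ\gamma$ is a form, then $\gamma$ is linear.
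\end{enumerate}
\end{lemma}

\begin{proof}
The partial derivatives of a non-singular form are a homogeneous system of parameters. So $\C[X]$ is a free module over the polynomial ring $\C[\nabla F]$, and any homogeneous lift of a basis of $\C[X]/(\nabla F)$ is a basis of this module. If $d\geq3$, we can include $X_1,\ldots,X_n$ in such a basis. This proves the first sentence.

For 1, take $a_2=\cdots=a_n=0$ in the definition. Taking the $a_i$ linear shows that the algebraic group in 2 has trivial Lie algebra, so it is finite. If $P(X+b)=P(X)$, or if $F(X+b)$ is a form, then $b\cdot\nabla F=0$, and $b=0$ by 1. This gives 2 and 3.
\end{proof}

\subsection{Integer points}
A property holds for \emph{almost all} $\xi\in\Z^n$ if the exceptions have natural density zero. The integer points of a hypersurface have density zero. If $E$ is a non-zero polynomial, the image of $\{E=0\}$ under $\nabla F$ lies in a hypersurface. Hence
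\begin{equation}\label{avoid}
\text{for almost all $\xi\in\Z^n$, we have $E(x)\neq0$ whenever $x\in\C^n$ and $\nabla F(x)=\xi$.}
\end{equation}

We use Hilbert's irreducibility theorem in the following form.

\begin{lemma}\label{lHilbert}
Let $K$ be a finitely generated extension of $\Q$, and let $D\in K[\xi_1,\ldots,\xi_n,Y]$ be absolutely irreducible, of positive degree in $Y$. For almost all $\xi\in\Z^n$, the polynomial $D(\xi,Y)$ has the same degree in $Y$ and is irreducible over $K$.
\end{lemma}

\begin{proof}
If $K$ is a number field, the exceptional $\xi\in K^n$ form a thin set. Its intersection with $\Q^n$ is thin, and has density zero in $\Z^n$ by a theorem of Cohen; see \cite[\S\S3.2--3.4]{Se}. In general, choose a normal finitely generated $\Q$--algebra $A$ with fraction field $K$ that contains the coefficients of $D$. By the Bertini--Noether theorem \cite[\S9.4]{FJ}, there is a maximal ideal $\mathfrak m$ such that $D\bmod\mathfrak m$ is absolutely irreducible, of the same degree in $Y$. The field $A/\mathfrak m$ is a number field. If $D(\xi,Y)\bmod\mathfrak m$ is irreducible of full degree, then $D(\xi,Y)$ is irreducible over $K$, because $A_{\mathfrak m}$ is integrally closed.
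\end{proof}

\begin{lemma}\label{lRoots}
Let $H\in\C[\xi_1,\ldots,\xi_n,Y]$ be irreducible, and not a multiple of $Y-p(\xi)$ for any $p\in\Q[\xi]$. For almost all $\xi\in\Z^n$, the polynomial $H(\xi,Y)$ has no root in $\Z$.
\end{lemma}

\begin{proof}
Suppose that $H$ is not proportional to a rational polynomial. Then its integer zeros are also zeros of a conjugate of $H$ that is coprime to $H$, so their $\xi$--coordinates lie in a hypersurface. We may therefore assume that $H\in\Z[\xi,Y]$. The case $\deg_YH=0$ is clear, and Lemma \ref{lHilbert} covers $\deg_YH\geq2$.

There remains $H=H_1(\xi)Y-H_0(\xi)$, with $H_0$, $H_1$ coprime and $H_1$ non-constant. Say that $H_1$ involves $\xi_1$. The ideal $(H_0,H_1)$ of $\Z[\xi]$ contains a non-zero polynomial $C(\xi')$ in $\xi'=(\xi_2,\ldots,\xi_n)$, and an integer root forces $H_1(\xi)\mid C(\xi')$. For almost all $\xi'$, we have $C(\xi')\neq0$ and $H_1(\cdot,\xi')$ is non-constant. In a box of side $X$, the divisor bound then leaves $O(X^{1/2})$ values of $\xi_1$.
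\end{proof}

\subsection{Critical values}
Let $K$ be a finitely generated subfield of $\R$ containing the coefficients of the forms under discussion. A point of $\C^n$ is \emph{generic} if its coordinates are algebraically independent over $K$. A subset of $\C^n$ that is constructible over $K$ either contains all generic points or lies in a hypersurface.

For a form $G$ of degree $d\geq2$ in $n'$ variables and $\eta\in\C^{n'}$, put
$$
V_G(\eta):=\{(d-1)G(y) : y\in\C^{n'},\ \nabla G(y)=\eta\}.
$$
By Euler's identity, this is the set of critical values of the polynomial $y\mapsto\eta\cdot y-G(y)$. It is therefore finite. It is stable under the automorphisms of $\C$ over $K(\eta)$, so its elements are algebraic over $K(\eta)$. For $\lambda>0$ we have
\begin{equation}\label{scaling}
V_G(\lambda\eta)=\lambda^{d/(d-1)}V_G(\eta).
\end{equation}

\begin{lemma}\label{lConjugate}
Let $F$ be admissible. For almost all $\xi\in\Z^n$, the elements of $V_F(\xi)$ are conjugate over $K$. Moreover, each of them comes from only one solution $x$ of $\nabla F(x)=\xi$, and $\det\Hess F(x)\neq0$.
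\end{lemma}

\begin{proof}
The closure of the image of $x\mapsto(\nabla F(x),(d-1)F(x))$ is a geometrically irreducible hypersurface $D(\xi,Y)=0$ defined over $K$, with $\deg_YD\geq1$. Differentiate the identity $D(\nabla F,(d-1)F)=0$. Since $(d-1)\nabla F=\Hess F\cdot X$ and $\det\Hess F\neq0$, we obtain
$$
\nabla_\xi D+x\,\partial_YD=0\quad\text{at every point }(\nabla F(x),(d-1)F(x)).
$$
By Lemma \ref{lHilbert}, for almost all $\xi$ the polynomial $D(\xi,Y)$ is irreducible over $K$. Its roots include $V_F(\xi)$ and are simple, so the displayed identity determines $x$ from the root. The last assertion follows from \eqref{avoid}.
\end{proof}

The next proposition is the heart of the paper. It puts no condition on the singularities of $G$.

\begin{prop}\label{key}
Let $F$ be an admissible form of degree $d$ in $n$ variables, and let $G$ be a form of degree $d$ in $n'\leq n$ variables. Put
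$$
Z_G(\xi):=\{\eta\in\C^{n'} : V_F(\xi)\subseteq V_G(\eta)\}.
$$
For almost all $\xi\in\Z^n$, the set $Z_G(\xi)$ is finite, it is empty if $n'<n$, and each of its integer points equals $B^\tr\xi$ for some $B\in\GL(n,\Q)$ with $F\circ B=G$.
\end{prop}

\begin{proof}
The set $Z:=\{(\xi,\eta) : \eta\in Z_G(\xi)\}$ is constructible over $K$, by elimination of quantifiers.

\smallskip\noindent\emph{Generic points.}
Let $\xi$ be generic. By Lemma \ref{lAdmissible} there is an $x$ with $\nabla F(x)=\xi$. Any such $x$ is generic and algebraic over $K(\xi)$. The derivations $\partial/\partial\xi_i$ extend uniquely to the algebraic closure of $K(\xi)$, and the critical value $s=\xi\cdot x-F(x)$ satisfies Legendre's relation
\begin{equation}\label{legendre}
\partial s/\partial\xi_i=x_i.
\end{equation}
By admissibility, $x_1,\ldots,x_n$ are linearly independent over $K(\xi)$. So $x$ has conjugates $x^{(1)},\ldots,x^{(n)}$ over $K(\xi)$ with $\det(x^{(j)}_i)\neq0$. By \eqref{legendre}, the corresponding $n$ elements of $V_F(\xi)$ have non-zero Jacobian. They are therefore algebraically independent over $K$.

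If $\eta\in Z_G(\xi)$, these $n$ elements are algebraic over $K(\eta)$. Hence $n'=n$, the point $\eta$ is generic, and $\eta$ is algebraic over $K(\xi)$. In particular, if $n'<n$, the projection of $Z$ contains no generic $\xi$ and so lies in a hypersurface. We assume from now on that $n'=n$.

\smallskip\noindent\emph{Polynomial maps.}
Write $Z$ as a finite union of irreducible locally closed sets over $\overline K$. At a generic point $(\xi,\eta)$ of one of them, $\xi_1,\ldots,\xi_n,\eta_i$ are algebraically dependent for each $i$, by what precedes. Multiplying the resulting relations, we find a non-zero $H\in\overline K[\xi,Y]$ such that $H(\xi,\eta_i)=0$ on $Z$ for all $i$. So $Z_G(\xi)$ is finite for generic $\xi$, and for almost all $\xi\in\Z^n$.

Apply Lemma \ref{lRoots} to the irreducible factors of $H$. We obtain finitely many polynomial maps $p:\Q^n\to\Q^n$ such that, for almost all $\xi\in\Z^n$, each integer point of $Z_G(\xi)$ is one of the $p(\xi)$. We may discard any $p$ for which $\{\xi : p(\xi)\in Z_G(\xi)\}$ lies in a hypersurface. The remaining $p$ satisfy $p(\xi)\in Z_G(\xi)$ for all generic $\xi$.

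\smallskip\noindent\emph{Linearity.}
Fix such a $p$ and a generic $\xi$. By \eqref{scaling}, $p(\lambda\xi)/\lambda$ lies in the finite set $Z_G(\xi)$ for all $\lambda\in\N$. Being a Laurent polynomial in $\lambda$, it is constant. So $p$ is linear, say $p(\xi)=B^\tr\xi$, and $B$ is invertible because $p(\xi)$ is generic.

Take $x$ and $s$ as above. As $s\in V_G(B^\tr\xi)$, there is a $y$ with $\nabla G(y)=B^\tr\xi$ and $G(y)=F(x)$. This $y$ is generic and algebraic over $K(\xi)$. Differentiating $s=\xi\cdot By-G(y)$ gives $\partial s/\partial\xi_i=(By)_i$, so $x=By$ by \eqref{legendre}. Thus $F(By)=G(y)$ at a generic point $y$, and $F\circ B=G$.
\end{proof}

\section{Phases and exponential sums}\label{sSums}
We write $e(y)=\exp(2\pi iy)$.

\subsection{Normalized weights}\label{sWeights}
A weight is \emph{normalized of level $M$} if it is supported on $M^{-1}\Z^n$ and depends only on $x\bmod\Z^n$ and on the signs of the $\ell(x)$. Any weight becomes normalized after a dilation of the variables.

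Let $\ell_0$ be the linear part of $\ell$. For $u\in\R^n\setminus\{0\}$, let $W(u)$ be the intersection of those hyperplanes $\ker\ell_0$ that contain $u$, with $W(u)=\R^n$ if there are none. A \emph{chamber} is a connected component of $\{u\neq0 : W(u)=\R^n\}$. If $u$ lies in a chamber, then $w$ agrees with a $\Z^n$--periodic function $w_u$ at all large points of a conic neighbourhood of $u$, and $w_u$ depends only on the chamber. We put
$$
\widehat w(u,\xi):=\sum_{a\in M^{-1}\Z^n/\Z^n}w_u(a)\,e(-a\cdot\xi)\qquad(\xi\in\Z^n).
$$
This depends only on $\xi\bmod M$. If every $w_u$ is zero, then $w$ is flat, since at each non-zero point of its support some $\vert\ell_0\vert$ is bounded by a fixed constant.

\subsection{The phase attached to a point}
Let $P$ have an admissible leading form $F$ of degree $d$. Let $x\in\R^n$ satisfy $F(x)>0$ and $\det\Hess F(x)\neq0$. Put
\begin{equation}\label{xiut}
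\xi=\nabla F(x),\qquad u=F(x)^{-1/d}x,\qquad t=\xi\cdot u=d\,F(x)^{(d-1)/d}.
\end{equation}
Then $u$ lies on $\Sigma:=\{F=1\}\subset\R^n$, and $\xi=(t/d)\nabla F(u)$.

The function $u'\mapsto\xi\cdot u'$ on $\Sigma$ has a critical point at $u$. Its Hessian there is the restriction of $-(t/d)\Hess F(u)$ to the tangent space. It is non-degenerate: by Euler's identity, the tangent space is the orthogonal complement of the non-isotropic vector $u$ for the form $\Hess F(u)$.

For $u'\in\Sigma$ near $u$ and small $\eps$, let $\rho(u',\eps)$ be the solution near $1$ of $\eps^dP(\rho u'/\eps)=1$. It is real-analytic, with $\rho(u',0)=1$. So $u'\mapsto\rho(u',\eps)\,\xi\cdot u'$ has a unique critical point near $u$. Its critical value $h(\eps)$ is analytic, with $h(0)=t$. We define
$$
\theta_P(x):=\frac{h(\eps)-t}{\eps}\in\R[[\eps]].
$$
For large $r$, the number $rh(1/r)$ is the critical value of $y\mapsto\xi\cdot y$ on the hypersurface $P(y)=r^d$, near the ray through $u$. This description shows that, for $\gamma(y)=By+b$,
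\begin{equation}\label{covariance}
\theta_{P\circ\gamma}(B^{-1}x)=\theta_P(x)-b\cdot\xi.
\end{equation}

\begin{lemma}\label{lPhases}
Let $P$ and $Q$ have the same admissible leading form $F$, and suppose that there is no $b\in\Q^n$ with $Q(X)=P(X+b)$. Let $M\geq1$. For almost all $\xi\in\Z^n$, and every real $x$ with $\nabla F(x)=\xi$ and $F(x)>0$, the series $\theta_P(x)-\theta_Q(x)$ is not a constant belonging to $M^{-1}\Z$.
\end{lemma}

\begin{proof}
Let $P-Q$ have leading form $E$, of degree $d-l$. Along the family $Q+\tau(P-Q)$, for $0\leq\tau\leq1$, we have $\partial\rho/\partial\tau=-\eps^lE(u')/d+O(\eps^{l+1})$. The derivative of a critical value with respect to a parameter is the partial derivative of the function at the critical point. Integrating over $\tau$ gives
\begin{equation}\label{difference}
\theta_P(x)-\theta_Q(x)=-(t/d)\,E(u)\,\eps^{l-1}+O(\eps^l).
\end{equation}
In particular, the constant term is $-E_1(x)$, where $E_1$ is the part of degree $d-1$ of $P-Q$.

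Suppose that $E_1$ is not of the form $b\cdot\nabla F$ with $b\in\Q^n$. Choose an irreducible $H$ with $H(\nabla F,ME_1)=0$. If $H$ were a multiple of $Y-p(\xi)$ with $p\in\Q[\xi]$, then comparing the terms of degree $d-1$ in $ME_1=p(\nabla F)$ would give a contradiction. So Lemma \ref{lRoots} shows that $ME_1(x)\notin\Z$ for almost all $\xi$.

Suppose now that $E_1=b\cdot\nabla F$ with $b\in\Q^n$. By \eqref{covariance}, replacing $Q(X)$ by $Q(X+b)$ changes $\theta_Q(x)$ by a constant. After this change $P-Q$ is still non-zero, and $l\geq2$. By \eqref{avoid} and \eqref{difference}, the series $\theta_P(x)-\theta_Q(x)$ is not constant for almost all $\xi$.
\end{proof}

\subsection{Local estimates}
Fix an integer $d\geq2$ and a smooth function $\chi\geq0$, not identically zero, supported in $(1,2)$. Let $(P,w)$ be a positive pair, where $w$ is normalized of level $M$, and $P$ has degree $d'\leq d$ and leading form $F$. A \emph{cutoff} is a smooth function $\psi$ on $\R^n\setminus\{0\}$ that is positively homogeneous of degree $0$. For $t>0$ and large $T$, put
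$$
S_\psi(t,T):=\sum_{P(y)>0}\psi(y)\,w(y)\,\chi\bigl(P(y)^{1/d}/T\bigr)\,e\bigl(-tP(y)^{1/d}\bigr).
$$
A quantity is \emph{negligible} if it is $O(T^{-A})$ for every $A$. Implied constants may depend on everything except $T$.

\begin{definition}
A point $u\in\R^n$ with $F(u)=1$ is \emph{stationary at $t$} if $d'=d$ and
$$
(t/d)\,\nabla F(u)\cdot v\in\Z\quad\text{for all } v\in W(u)\cap\Z^n.
$$
\end{definition}

\begin{lemma}\label{lNonstationary}
If $F(u)=1$ and $u$ is not stationary at $t$, then $S_\psi(t,T)$ is negligible for every cutoff $\psi$ supported in a small enough conic neighbourhood of $u$.
\end{lemma}

\begin{proof}
Put $U=T^{d/d'}$ and $\varphi_U(y)=(U^{-d'}P(Uy))^{1/d}$, so that $P(y)^{1/d}=T\varphi_U(y/U)$. The points that contribute have $\vert y\vert\asymp U$. On compact subsets of the neighbourhood, $\varphi_U$ tends to $F^{1/d}$ with all its derivatives.

Choose $v\in W(u)\cap\Z^n$ as follows. If $d'=d$, require $(t/d)\nabla F(u)\cdot v\notin\Z$. If $d'<d$, require $\nabla F(u)\cdot v\neq0$; this is possible because $W(u)$ is rational and contains $u$. Each $\ell$ is either constant in the direction $v$, or of constant sign at the large points of the neighbourhood. So $w$ is constant on the contributing points of each progression $a+\Z v$.

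There are $O(U^n)$ relevant progressions, and we may take $\vert a\vert\ll U$. Poisson summation on one of them gives a bounded multiple of
$$
\sum_{\nu\in\Z}U\int_\R\psi(a/U+\tau v)\,\chi\bigl(\varphi_U(a/U+\tau v)\bigr)\,e\bigl(\nu U\tau-tT\varphi_U(a/U+\tau v)\bigr)\,d\tau.
$$
The derivative of the phase is $\nu U-tT\,v\cdot\nabla\varphi_U$. If $d'=d$, then $U=T$ and $t\,v\cdot\nabla\varphi_U$ stays away from $\Z$. If $d'<d$, then $U/T\to\infty$ and $\vert v\cdot\nabla\varphi_U\vert\asymp1$. In both cases the derivative is $\gg T(1+\vert\nu\vert)$ in absolute value, and the higher derivatives are $O(T)$. Repeated integration by parts proves the lemma.
\end{proof}

\begin{lemma}\label{lStationary}
Suppose that $d'=d$ and that $F$ is admissible. Let $x$, $\xi$, $u$, $t$ be as in \eqref{xiut}, with $\xi\in\Z^n$ and $u$ in a chamber. There is a series $A(\eps,z)\in\C[z][[\eps]]$ with the following property. Let $k\equiv1\bmod M$ be a fixed positive integer, and let $\psi$ be a cutoff equal to $1$ near $u$ and supported in a small enough conic neighbourhood of $u$. Then, as $T\to\infty$, we have the asymptotic expansion
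$$
S_\psi(kt,T)\sim k^{-(n-1)/2}\,\widehat w(u,\xi)\sum_{l\geq0}a_l(k)\int\chi(r/T)\,r^{(n-1)/2-l}\,dr,
$$
where
$$
\sum_{l\geq0}a_l(k)\,\eps^l=e\bigl(k\theta_P(x)\bigr)\,A(\eps,1/k).
$$
Moreover, $A(0,z)$ is a non-zero constant $c(F,x)$, and $c(F,B^{-1}x)=c(F,x)$ for every $B\in\Aut(F,\Q)$.
\end{lemma}

\begin{proof}
We may replace $w$ by $w_u$. Poisson summation gives
$$
S_\psi(kt,T)=\sum_{\xi'\in\Z^n}\widehat w(u,\xi')\int\psi(y)\,\chi\bigl(P(y)^{1/d}/T\bigr)\,e\bigl(\xi'\cdot y-ktP(y)^{1/d}\bigr)\,dy.
$$
On the support of the integrand, the gradient of $ktP^{1/d}$ is within $1/2$ of $k\xi$. After the substitution $y\mapsto Ty$, integration by parts shows that the terms $\xi'\neq k\xi$ have negligible sum. Also $\widehat w(u,k\xi)=\widehat w(u,\xi)$.

Let $du'$ be the measure on $\Sigma$ for which Lebesgue measure is $\lambda^{n-1}d\lambda\,du'$ in the coordinates $y=\lambda u'$. In the remaining integral, put $y=r\rho(u',\eps)u'$ with $\eps=1/r$. Then $P(y)=r^d$ and $dy=r^{n-1}\Delta(u',\eps)\,dr\,du'$, where $\Delta=\rho^{n-1}(\rho-\eps\,\partial_\eps\rho)$. The integral becomes
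$$
\int\chi(r/T)\,r^{n-1}e(-ktr)\int_\Sigma\psi(u')\,\Delta(u',\eps)\,e\bigl(kr\,\rho(u',\eps)\,\xi\cdot u'\bigr)\,du'\,dr.
$$
We apply the method of stationary phase with the parameter $\eps$ \cite[Theorems 7.7.5 and 7.7.6]{Ho}. Uniformly for small $\eps$, the inner integral has the expansion
$$
e\bigl(kr\,h(\eps)\bigr)\,(kr)^{-(n-1)/2}\sum_{j\geq0}(kr)^{-j}c_j(\eps).
$$
The $c_j$ are smooth and $c_0(0)\neq0$. They depend only on the germs of the phase and the amplitude at the critical point, so they do not depend on $k$ or $\psi$. (For $n=1$ the inner integral is a single term.)

Now $kr\,h(\eps)-ktr=k\theta_P(x)$. Taylor expansion in $\eps$ gives the result, with $A(\eps,z)$ the formal series $\sum_j(\eps z)^jc_j(\eps)$. The constant $c_0(0)$ is determined by the function $\xi\cdot u'$ and the measure $du'$ near $u$. Every $B\in\Aut(F,\Q)$ preserves $\Sigma$ and $du'$, since $\det B=\pm1$. This proves the last assertion.
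\end{proof}

\subsection{Separating the phases}
The next lemma is a formal version of the classical independence of exponentials.

\begin{lemma}\label{lSeparation}
Let $M,J\geq1$. Let $\mathcal K\subseteq1+M\Z$ be a set of positive integers that contains $k_0,k_0+M,\ldots,k_0+(J-1)M$ for arbitrarily large $k_0$. Consider at most $J$ series $\theta_j\in\R[[\eps]]$, no two of which differ by an element of $M^{-1}\Z$. If $A_j\in\C[z][[\eps]]$ and
$$
\sum_je(k\theta_j)\,A_j(\eps,1/k)=0\quad\text{for all }k\in\mathcal K,
$$
then every $A_j$ is zero.
\end{lemma}

\begin{proof}
Write $\theta_j=\beta_j+\vartheta_j$ with $\beta_j\in\R$ and $\vartheta_j\in\eps\R[[\eps]]$, and put $\zeta_j=e(M\beta_j)$. Each coefficient of our identity, as a series in $\eps$, has the shape
$$
\sum_\zeta\zeta^{(k-1)/M}f_\zeta(k)=0,
$$
where $\zeta$ runs over the distinct $\zeta_j$ and the $f_\zeta$ are Laurent polynomials. Suppose that they are not all zero. Let $b_\zeta$ be their coefficients at the highest power of $k$ that occurs. Then $\sum_\zeta\zeta^i\,\zeta^{(k_0-1)/M}b_\zeta\to0$ as $k_0\to\infty$, for $0\leq i<J$. Inverting a Vandermonde matrix and using $\vert\zeta\vert=1$, we find that all the $b_\zeta$ vanish, a contradiction.

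So, with $\kappa$ an indeterminate, we have for each $\zeta$
$$
\sum_{\zeta_j=\zeta}e(\beta_j)\,e(\kappa\vartheta_j)\,A_j(\eps,1/\kappa)=0\quad\text{in }\C[\kappa,\kappa^{-1}][[\eps]].
$$
The $\vartheta_j$ in such a sum are distinct. It remains to see that the $e(\kappa\vartheta_j)$, for distinct $\vartheta_j$, are linearly independent over $\C[\kappa^{-1}][[\eps]]$.

Take a shortest relation $\sum_jC_j\,e(\kappa\vartheta_j)=0$ with non-zero coefficients. It has at least two terms. Differentiate it with respect to $\kappa$ and eliminate the first term. By minimality, all the coefficients of the new relation vanish. In particular,
$$
C_1C_2'-C_1'C_2=2\pi i\,(\vartheta_1-\vartheta_2)\,C_1C_2.
$$
As a series in $\kappa^{-1}$ over the domain $\C[[\eps]]$, the right side has the same order as $C_1C_2$, while the left side has larger order. This is impossible.
\end{proof}

\section{\texorpdfstring{Beginning of the proof of Theorem \ref{main}}{Beginning of the proof of the theorem}}\label{sBeginning}
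\subsection{Normalizations}
Let $F_i$ be the leading form of $P_i$, and write $(P,F,d,n)=(P_1,F_1,d_1,n_1)$. Let $K$ be the field generated by the coefficients of the $F_i$. Replacing $w_1$ by its average over $\Aut(P,\Q)$ does not change $R(P,w_1;m)$. So we assume that $w:=w_1$ is invariant and not flat, and we look for a contradiction.

After dilating the variables, all the $w_i$ are normalized of a common level $M$. Let
$$
\mathcal J:=\{(i,B) : d_i=d,\ n_i=n,\ B\in\GL(n,\Q),\ F\circ B=F_i\}.
$$
This set contains $(1,{\rm id})$ and is finite by Lemma \ref{lAdmissible}. We replace $M$ by a multiple, so that $MB$ has integer entries for all $(i,B)\in\mathcal J$. Put
$$
J:=\vert\mathcal J\vert,\qquad N:=\prod_{0\leq j<J}(1+jM).
$$
For each $i$ with $d_i=d$, consider the restrictions of $F_i$ to the finitely many subspaces $W(u')$ attached to $w_i$. We write each restriction in a basis of $W(u')\cap\Z^{n_i}$, using the standard basis when $W(u')=\R^{n_i}$. Let $\mathcal G$ be the set of non-zero forms obtained in this way. They have degree $d$ and at most $n$ variables.

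\subsection{The choice of the frequency}
\begin{step}\label{stChoice}
There is an $x\in\R^n$ in a chamber of $w$, with $F(x)>0$ and $\xi:=\nabla F(x)\in\Z^n$, such that
\begin{enumerate}
\item[(a)] $\widehat w(x,\xi)\neq0$,
\item[(b)] $\xi$ satisfies the conclusion of Lemma \ref{lConjugate},
\item[(c)] $N\xi$ satisfies the conclusion of Proposition \ref{key} for every $G\in\mathcal G$,
\item[(d)] if $(i,B)\in\mathcal J$ and $\theta_{P_i}(B^{-1}x)-\theta_P(x)\in M^{-1}\Z$, then $i=1$ and $B$ is the linear part of an element of $\Aut(P,\Q)$.
\end{enumerate}
\end{step}

\begin{proof}
Since $w$ is not flat, it has a chamber $\mathcal U$ whose periodic function is non-zero. So (a) holds for all $x\in\mathcal U$ and all $\xi$ in some class modulo $M$. The pair $(P,w)$ is positive, so $F>0$ on $\mathcal U$. As $\det\Hess F\neq0$, the set $\nabla F(\mathcal U)$ contains a non-empty open cone. The points of our class in this cone have positive density, and (b) and (c) hold for almost all $\xi$.

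For (d), note that $Q=P_i\circ B^{-1}$ has leading form $F$, and that $\theta_{P_i}(B^{-1}x)=\theta_Q(x)$ by \eqref{covariance}. By Lemma \ref{lPhases}, for almost all $\xi$ the hypothesis of (d) implies $Q(X)=P(X+b)$ with $b\in\Q^n$. Then $P_i(y)=P(By+b)$, so $P_i$ is equivalent to $P$ and $i=1$.
\end{proof}

We fix this $x$, define $u$ and $t$ by \eqref{xiut}, and put $s=(d-1)F(x)\in V_F(\xi)$. By (c) and \eqref{scaling}, the sets $Z_G(\xi)=N^{-1}Z_G(N\xi)$ are finite for $G\in\mathcal G$. Let $q$ be a common denominator of their rational points, and put
$$
\mathcal K:=\{1+jM+lqM : 0\leq j<J,\ l\geq0\}.
$$
This set contains $1$ and satisfies the hypothesis of Lemma \ref{lSeparation}.

\subsection{Restricting the stationary points}
Let
$$
\Omega:=\{(i,B^{-1}u) : (i,B)\in\mathcal J,\ B^\tr\xi\in\Z^n\}.
$$
It contains $(1,u)$ and has at most $J$ elements.

\begin{step}\label{stStationary}
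Let $k\in\mathcal K$. A point $u'$ is stationary at $kt$ for $(P_i,w_i)$ if and only if $(i,u')\in\Omega$. In that case $u'$ lies in a chamber of $w_i$.
\end{step}

\begin{proof}
If $F\circ B=F_i$, then $(t/d)\nabla F_i(B^{-1}u)=B^\tr\xi$. So the elements of $\Omega$ are stationary at $kt$.

Conversely, let $u'$ be stationary at $kt$ for $(P_i,w_i)$. Let $G\in\mathcal G$ be the restriction of $F_i$ to $W(u')$. Consider the point $y=F(x)^{1/d}u'$ of $W(u')$, and put $\eta=\nabla G(y)=(t/d)\nabla G(u')$. By definition, $k\eta$ is integral. Also $(d-1)G(y)=s$, so $s\in V_G(\eta)$.

Since $\eta$ is rational, $V_G(\eta)$ is stable under conjugation over $K$. By (b) it therefore contains all of $V_F(\xi)$, which means that $\eta\in Z_G(\xi)$. By (c), the form $G$ has $n$ variables. Hence $n_i=n$, the point $u'$ lies in a chamber, and $G=F_i$.

Write $k=1+jM+lqM$. Both $k\eta$ and $q\eta$ are integral. So $(1+jM)\eta$ is integral, and so is $N\eta$. By (c) again, $\eta=B^\tr\xi$ with $(i,B)\in\mathcal J$. Then $M\eta$ is integral, and $k\equiv1\bmod M$ shows that $\eta\in\Z^n$.

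Finally, $\nabla F(By)=\xi$ and $(d-1)F(By)=s$. By the uniqueness in (b) we have $By=x$, that is, $u'=B^{-1}u$.
\end{proof}

\section{\texorpdfstring{End of the proof of Theorem \ref{main}}{End of the proof of the theorem}}\label{sEnd}
\subsection{A formal identity}
For each $\alpha\in\Omega$, choose $(i,B)\in\mathcal J$ with $\alpha=(i,B^{-1}u)$. Lemma \ref{lStationary} applies to $(P_i,w_i)$ at the point $B^{-1}x$, with the same number $t$. Let $A_\alpha$ be the series that it provides, and put
$$
\theta_\alpha:=\theta_{P_i}(B^{-1}x),\qquad \widehat w_\alpha:=\widehat{w_i}(B^{-1}u,B^\tr\xi).
$$

\begin{step}\label{stIdentity}
If \eqref{relation} holds, then for all $k\in\mathcal K$ we have
\begin{equation}\label{identity}
\sum_{\alpha\in\Omega}\widehat w_\alpha\,e(k\theta_\alpha)\,A_\alpha(\eps,1/k)=0\quad\text{in }\C[[\eps]].
\end{equation}
\end{step}

\begin{proof}
Fix $k\in\mathcal K$, and consider
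\begin{equation}\label{total}
S(kt,T):=\sum_{m>0}\chi(m^{1/d}/T)\,e(-ktm^{1/d})\sum_{i=1}^IR(P_i,w_i;m).
\end{equation}
By positivity, the rays through the large points of the support of $w_i$ meet $\{F_i=1\}$ inside a compact set. We enlarge this set to contain the stationary points, which are finite in number by Step \ref{stStationary}. Cover it by finitely many of the conic neighbourhoods from Lemmas \ref{lNonstationary} and \ref{lStationary}, so that each stationary point lies in the closure of only its own neighbourhood.

A partition of unity now writes $S(kt,T)$ as a finite sum of sums $S_\psi(kt,T)$. There is one for each $\alpha\in\Omega$, with $\psi=1$ near the stationary point, and the others are negligible. Thus $S(kt,T)$ has an expansion as in Lemma \ref{lStationary}, whose coefficients are those of the left side of \eqref{identity}, multiplied by $k^{-(n-1)/2}$.

The integrals $\int\chi(r/T)r^{(n-1)/2-l}dr$ are non-zero multiples of distinct powers of $T$. By \eqref{relation}, $S(kt,T)=0$ for large $T$. So all the coefficients vanish.
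\end{proof}

\subsection{Cancellation is impossible}
Let $\Omega_0$ be the set of $\alpha\in\Omega$ such that $\theta_\alpha-\theta_P(x)\in M^{-1}\Z$. It contains $(1,u)$.

\begin{step}\label{stEqual}
For every $\alpha\in\Omega_0$ we have
$$
\widehat w_\alpha\,e\bigl(\theta_\alpha-\theta_P(x)\bigr)\,A_\alpha(0,z)=\widehat w(u,\xi)\,c(F,x)\neq0.
$$
\end{step}

\begin{proof}
By Step \ref{stChoice}(d), $\alpha=(1,B^{-1}u)$, where $\sigma(y)=By+b$ belongs to $\Aut(P,\Q)$ for some $b$. By \eqref{covariance}, $\theta_\alpha-\theta_P(x)=-b\cdot\xi$. By Lemma \ref{lStationary}, $A_\alpha(0,z)=c(F,x)$.

The invariance $w\circ\sigma=w$ gives $w_{B^{-1}u}=w_u\circ\sigma$. Now $\widehat w(u,\xi)$ is the mean value, per unit volume, of $w_u(a)e(-a\cdot\xi)$. Since $\det B=\pm1$, the substitution $a\mapsto\sigma(a)$ gives $\widehat w_\alpha=e(b\cdot\xi)\,\widehat w(u,\xi)$. Multiplying the three factors proves the equality, and its right side is non-zero by Step \ref{stChoice}(a).
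\end{proof}

Suppose that \eqref{relation} holds. Group the terms of \eqref{identity} according to the class of $\theta_\alpha$ modulo $M^{-1}\Z$. Note that $e(k\beta)=e(\beta)$ for $\beta\in M^{-1}\Z$ and $k\in\mathcal K$. Lemma \ref{lSeparation} then shows that each group vanishes separately. In particular,
$$
\sum_{\alpha\in\Omega_0}\widehat w_\alpha\,e\bigl(\theta_\alpha-\theta_P(x)\bigr)\,A_\alpha(\eps,z)=0.
$$
Setting $\eps=0$ contradicts Step \ref{stEqual}. This proves the first part of the theorem.

\subsection{The case of forms}
Suppose that all the $P_i$ are forms and that only \eqref{weakrelation} holds. All the $\theta_\alpha$ are then zero, so $\Omega=\Omega_0$. The expansion of \eqref{total} obtained in the proof of Step \ref{stIdentity} did not use \eqref{relation}. For $k=1$, together with Step \ref{stEqual}, it gives
$$
S(t,T)\sim\vert\Omega\vert\,\widehat w(u,\xi)\,c(F,x)\int\chi(r/T)\,r^{(n-1)/2}\,dr.
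$$
Hence $\vert S(t,T)\vert\gg T^{(n+1)/2}$. On the other hand, partial summation in \eqref{total} and the bound \eqref{weakrelation} give $S(t,T)=o(T^{(n+1)/2})$. This contradiction finishes the proof of Theorem \ref{main}.

\end{document}
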